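\documentclass[10pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\def\A{{\mathbb A}}\def\C{{\mathbb C}}\def\Q{{\mathbb Q}}\def\Z{{\mathbb Z}}\def\F{{\mathbb F}}
\def\GL{{\rm GL}}\def\Sym{{\rm Sym}}\def\Her{{\rm Her}}\def\Hom{{\rm Hom}}
\def\Sel{{\rm Sel}}\def\Eis{{\rm Eis}}\def\Frob{{\rm Frob}}\def\res{{\rm res}}
\def\Dc{D_{\rm cris}}\def\Dr{D_{\rm rig}}\def\diag{{\rm diag}}
\def\m{{\bf m}}\def\n{{\bf n}}\def\h{{\bf h}}\def\bE{{\bf E}}
\def\cE{{\mathcal E}}\def\cD{{\mathcal D}}\def\cL{{\mathcal L}}\def\cO{{\mathcal O}}
\def\q{{\mathfrak q}}\def\f{{\mathfrak f}}\def\<{\langle}\def\>{\rangle}

\title[Non-vanishing of twisted central values]{Non-vanishing of twisted central values for $\GL_{2d}$\\ over totally real fields}
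\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
Let $\pi$ be a unitary, cohomological, essentially self-dual cuspidal representation of $\GL_{2d}$ over a totally real field. For $d\geq3$, character twists of $\pi$ with non-zero central value have been obtained when $\pi$ is ordinary and has a critical point besides the center. We remove both assumptions. We only need one prime at which the Galois representation of $\pi$ is residually irreducible and the Satake parameters are regular. Such a prime exists, for instance, if $d\leq7$, if $d$ is odd, or if $\pi$ is square-integrable at a finite place. In particular, any finite set of odd symmetric power $L$-functions of a non-CM Hilbert modular form of even weights has infinitely many common twists that do not vanish at the center. We deduce the remaining case of Deligne's conjecture for symmetric cube $L$-functions of Hilbert modular forms.
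\end{abstract}
\maketitle

\section{Introduction}

Given a cuspidal automorphic representation $\pi$ of $\GL_N$ over a number field, one expects that $L(\frac12,\pi\otimes\chi)\neq0$ for infinitely many Hecke characters $\chi$ of finite order. For $N=2$ this was proved by Shimura \cite{Sh77} for elliptic modular forms and by Rohrlich \cite{Roh} in general. Over $\Q$, it was proved by Luo \cite{Luo} for $N=3$ and by Radziwi{\l}{\l} and Yang \cite{RY} for $N=4$. For larger $N$, the analytic results \cite{BR}, \cite{Luo} stay away from the center. Dimitrov, Januszewski, and Raghuram \cite{DJR} reached the center in arbitrary even rank by means of $p$-adic $L$-functions. They start from a non-central critical value, and they need $\pi$ to be ordinary at $p$. The first requirement excludes the symmetric powers of forms of weight two. As for the second, ordinary primes are not known to exist in general.

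In this paper we work with neither requirement. We show that a central zero of $L(s,\pi\otimes\chi)$ produces a Selmer class for some Tate twist, and then we construct characters $\chi$ for which the Selmer groups of all Tate twists vanish. The same two-step pattern underlies the result of Bhargava and Shankar \cite{BS} on elliptic curves of analytic rank zero.

The first step goes back to Bella\"iche--Chenevier \cite{BC} and Skinner--Urban \cite{SU}. The closest result is due to Wan \cite{Wan}, who allows twists which are not self-dual. He assumes that $\pi$ is ordinary and that $0$ and $1$ are not Hodge--Tate weights. The difficulty is that a certain $p$-adic Klingen Eisenstein series on ${\rm U}(n+1,n+1)$, whose constant terms vanish with the $L$-value, might itself be zero. We do not decide whether it is. Instead we consider the analogous series on ${\rm U}(n+j,n+j)$ for all $j$ and take the first non-zero one, in imitation of the tower of theta lifts of Rallis \cite{Ral}. The main point is that the tower is not identically zero. We deduce this from the basis problem for theta series and a property of the Cartier operator. Since we have no bound for $j$, the second step has to treat infinitely many Selmer groups at once.

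Our motivation comes from the work of Chen \cite{Chen}. From the algebraicity of balanced triple product $L$-values he deduced Deligne's conjecture for symmetric cube $L$-functions of Hilbert modular forms of weights at least $3$. When some weight equals $2$, his argument is subject to a non-vanishing hypothesis, which we can now remove.

\subsection{Main results}
\subsubsection{Standard $L$-functions}
Let $F$ be a totally real field and $\pi$ a unitary cuspidal automorphic representation of $\GL_{2d}(\A_F)$. We assume:
\begin{itemize}
\item[(A)] For $v\mid\infty$, the parameter of $\pi_v$ restricted to $\C^\times$ is the sum of the characters $(z/\bar z)^{\pm a_{i,v}}$, where $a_{1,v}>\dots>a_{d,v}>0$ belong to $\Z+\frac12$.
\item[(B)] $\pi^\vee\simeq\pi\otimes\omega^{-1}$ for a finite order Hecke character $\omega$ of parallel signature.
\end{itemize}
Thus $\pi$ is cohomological and $s=\frac12$ is critical. It is the only critical point if some $a_{d,v}$ equals $\frac12$. For a prime $p$ and an isomorphism $\iota:\C_p\simeq\C$, let $\rho_\pi=\rho_{\pi,\iota}$ be the Galois representation of $\pi$. We say $\pi_v$ is \emph{regular} if it is unramified and its Satake parameters are $2d$ distinct numbers of the form $\alpha_1,\dots,\alpha_d,\omega(\varpi_v)\alpha_1^{-1},\dots,\omega(\varpi_v)\alpha_d^{-1}$. We say $(p,\iota)$ is \emph{good} for $\pi$ if $p$ is odd and splits completely in $F$, $\pi_v$ is regular for all $v\mid p$, and the reduction of $\rho_{\pi}$ is absolutely irreducible. No condition is imposed on $p$-adic valuations. For comparison, we recall \cite[Theorem A]{DJR}.

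\begin{thm}[Dimitrov--Januszewski--Raghuram]
Assume $\pi$ has a Shalika model, $a_{d,v}>\frac12$ for all $v\mid\infty$, and $\pi$ is unramified and ordinary for the parabolic subgroup of type $(d,d)$ at all places above $p$. Then $L(\frac12,\pi\otimes\chi\circ{\rm N}_{F/\Q})\neq0$ for almost all Dirichlet characters $\chi$ of $p$-power conductor.
\end{thm}

Our main theorem holds in every weight and at non-ordinary primes.

\begin{thm}\label{T:main}
Let $\pi_1,\dots,\pi_s$, of arbitrary ranks, satisfy (A) and (B), and assume some $(p,\iota)$ is good for all of them. There exist a finite order Hecke character $\chi_*$ of $F$, of any prescribed signature, and a set of primes $\q$ of $F$ of positive density, each equipped with a Hecke character $\chi_\q$ of conductor $\q$ and of a fixed $p$-power order, such that
\[
\prod_{i=1}^sL(\tfrac12,\pi_i\otimes\chi_*\chi_\q)\neq0 .
\]
\end{thm}

\begin{cor}\label{C:main}
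Let $\pi$ satisfy (A) and (B). In each of the following cases, $L(\frac12,\pi\otimes\chi)\neq0$ for infinitely many finite order Hecke characters $\chi$ of any prescribed signature:
\begin{itemize}
\item[(1)] $\rho_{\pi,\iota}$ is irreducible for all $\iota$ and all $p$ in a set of density one;
\item[(2)] $\pi_v$ is square-integrable at some finite place;
\item[(3)] $d\leq7$, or $d$ is odd, or $d$ is twice a prime;
\item[(4)] $\pi_v$ is regular for all $v$ in a set of density one.
\end{itemize}
\end{cor}

\begin{rmk}
Condition (1) is conjectured to hold always, but we do not prove that every $\pi$ has a good prime. We use Mok's classification \cite{Mok} for quasi-split unitary groups, so our results rest on the same foundations as that memoir, including the stabilization of the twisted trace formula.
\end{rmk}

\subsubsection{Symmetric power $L$-functions}
Let $\pi$ be the unitary cuspidal representation of $\GL_2(\A_F)$ attached to a Hilbert newform $f_\pi$ of even weights $(k_v)_{v\mid\infty}$, with central character $\omega_\pi$. For example, $\pi$ may come from a modular elliptic curve.

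\begin{thm}\label{T:sym}
Assume $\pi$ is non-CM and let $s\geq1$. There are infinitely many finite order Hecke characters $\chi$, of any prescribed signature, such that $L(\frac12,\pi,\Sym^{2i-1}\otimes\chi)\neq0$ for all $1\leq i\leq s$.
\end{thm}

Let $G(\cdot)$, $\Vert f_\pi\Vert$, and $p(\pi,\cdot)$ be the Gauss sum, the Petersson norm, and Shimura's periods, normalized as in \cite[\S\,1]{Chen}. Together with \cite[Theorem 1.6]{Chen}, the next result proves \cite[Conjecture 1.3]{Chen} in all weights.

\begin{thm}\label{T:DC}
Assume $\min_vk_v=2$. For every finite order Hecke character $\chi$, the number
\[
\Lambda(\pi,\chi)=\frac{L^{(\infty)}(\frac12,\pi,\Sym^3\otimes\chi)}{(2\pi\sqrt{-1})^{2\sum_vk_v}\cdot G(\chi\omega_\pi)^2\cdot p(\pi,-{\rm sgn}(\chi))^2\cdot\Vert f_\pi\Vert}
\]
satisfies $\sigma(\Lambda(\pi,\chi))=\Lambda({}^\sigma\!\pi,{}^\sigma\!\chi)$ for all $\sigma\in{\rm Aut}(\C)$.
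\end{thm}

In \S\,\ref{S:Eis} we construct overconvergent Siegel Eisenstein series of low weight and identify them with classical series at the center. In \S\,\ref{S:tower} we study their pullbacks and obtain a cusp form from a central zero. The main results are proved in \S\,\ref{S:proofs}, except for Proposition \ref{P:Selmer} on Selmer groups of twists, whose proof occupies \S\,\ref{S:Selmer}.

\subsection{Notation}\label{SS:notation}
We fix $(p,\iota)$ with $p$ odd and identify $\C_p$ with $\C$. For $x\in\Q^\times$, let $\<x\>=x|x|_p$ be its prime-to-$p$ part. For a finite place $v$, the symbols $\cO_v,\varpi_v,q_v$ have their usual meaning. Frobenius elements are geometric and correspond to uniformizers. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$, and $V(i)=V\otimes\varepsilon^i$. The Galois representation of a regular algebraic polarizable cuspidal representation of $\GL_N$ has Frobenius eigenvalues $q_v^{(N-1)/2}\alpha$, where $\alpha$ runs through the Satake parameters. At an unramified place above $p$ it is crystalline, and the same formula gives the eigenvalues of $\varphi$. Such automorphic representations are essentially tempered everywhere (see \cite[Theorem 2.1.1]{BLGGT} and \cite{Car}).

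In \S\S\,\ref{S:Eis}--\ref{SS:converse} we fix the following data.
\begin{itemize}
\item An integer $n\geq1$ and a field $K=FK_0$, with $K_0$ imaginary quadratic, in which $p$ splits completely. We write $c$ for the conjugation and $\eta$ for the quadratic character of $K/F$.
\item A non-empty finite set $S$ of finite places of $F$, prime to $p$, which generates the narrow class group and contains the places above $2$ and above the primes ramified in $K$. A rational prime lying below both a place in $S$ and a place outside $S$ is required to split in $K_0$.
\item A finite order Hecke character $\xi$ of $K$, unramified outside $S$, such that $\xi^2|_{F_v^\times}$ is ramified for all $v\in S$.
\end{itemize}

\section{Overconvergent Siegel Eisenstein series}\label{S:Eis}

The aim of this section is Proposition \ref{P:center}.

\subsection{Hermitian modular forms}
Let $G_m={\rm U}(m,m)$ be the unitary group over $F$ of $\left(\begin{smallmatrix}0&1_m\\-1_m&0\end{smallmatrix}\right)$. Its Siegel parabolic subgroup $P_m$ consists of the products of $\n(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$, $x\in\Her_m$, and $\m(a)=\diag(a,a^{*-1})$, $a\in{\rm R}_{K/F}\GL_m$. By a \emph{level} we mean a group $\mathcal K_S\prod_{v\notin S}G_m(\cO_v)$ with $\mathcal K_S$ open, compact, and sufficiently small. A holomorphic automorphic form $f$ has weight $\kappa$ if it has type $(\det k_1/\det k_2)^\kappa$ under ${\rm U}(m)\times{\rm U}(m)$ at each real place. The classical weight is then $2\kappa$. For $x,y$ archimedean and $g\in G_m(\A_{F,f})$, we have
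\[
f(\n(x)\m(y)g)=|\det y|_K^\kappa\sum_{T\geq0}{\bf a}(T,g;f)\,e^{2\pi\sqrt{-1}\,{\rm tr}_{F/\Q}{\rm tr}(T(x+\sqrt{-1}yy^*))}.
\]
The \emph{$q$-expansion} of $f$ is the function ${\bf a}(T,g;f)$ on those $g$ with trivial component above $p$, and $\Vert f\Vert$ is the supremum of its $p$-adic absolute values. We write $M_\kappa\supset S_\kappa$ for the forms and cusp forms of a given level.

Let $v=w\bar w\notin S$ be split in $K$, so that $G_m(F_v)=\GL_{2m}(K_w)$. Let $T_{w,i}$ be the double coset of $\diag(\varpi_w1_i,1_{2m-i})$ and, in weight $\kappa$, put
\[
H_w(X)=\sum_{i=0}^{2m}(-1)^iq_w^{i(i-1)/2+i(\kappa-m)}T_{w,i}X^i.
\]
On an unramified representation with Satake parameters $\alpha$, it acts by $\prod_\alpha(1-q_w^{\kappa-1/2}\alpha X)$.

For $w\mid p$ we also use forms invariant under the Siegel parahoric subgroup. Let $t_{w,i}$ be $p^{i(\kappa-m)}$ times the parahoric double coset of $\m(\diag(\varpi_w1_i,1_{m-i}))$, and put
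\[
U_w(X)=\sum_{i=0}^m(-1)^ip^{i(i-1)/2}t_{w,i}X^i,\qquad U=\prod_{w\mid p}t_{w,m}.
\]
These operators commute, and their eigenvalues are read off from the Jacquet module along $P_m$. In an unramified principal series, each set $I$ of $m$ Satake parameters at $w$ gives an eigenvector with
\begin{equation}\label{E:refine}
U_w(X)=\prod_{\alpha\in I}(1-p^{\kappa-1/2}\alpha X),\qquad U_{\bar w}(X)=\prod_{\alpha\notin I}(1-p^{\kappa-1/2}\alpha^{-1}X).
\end{equation}
Choose the Levi parts of the coset representatives in $\GL_m(K)$. Writing ${\bf 1}_p$ for the characteristic function of the $p$-integral matrices, we find
\begin{equation}\label{E:t}
{\bf a}(T,g;t_{w,i}f)={\bf 1}_p(T)\sum_\gamma\<{\rm N}_{K/\Q}\det\gamma\>^{-\kappa}\,{\bf a}(\gamma^*T\gamma,\m(\gamma)^{-1}g;f).
\end{equation}
Here $\gamma$ runs through a finite set independent of $\kappa$, and $\m(\gamma)$ is embedded away from $p$. Hence $\Vert t_{w,i}f\Vert\leq\Vert f\Vert$, and the action on $q$-expansions is continuous in $\kappa\in\Z/(p-1)\times\Z_p$. The latter is also true of $H_w$ for $w\nmid p$. For $w\mid p$, the Iwasawa decomposition expresses $p^{i(\kappa-m)}T_{w,i}$ as $t_{w,i}$ (zero if $i>m$) plus finitely many terms of the same shape, each carrying a factor $p^{2b\kappa}$ with $b\geq1$. Therefore, coefficientwise,
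\begin{equation}\label{E:HU}
\Vert(H_w(X)-U_w(X))f\Vert\leq Cp^{-2\kappa}\Vert f\Vert\qquad(f\in M_\kappa,\ \kappa\geq0),
\end{equation}
with $C$ independent of $\kappa$.

\subsection{Overconvergent forms}
We recall the facts we need. See \cite{Lan1}, \cite{Lan2} for (O1) and \cite{BPS}, \cite{Bra} for (O2) and (O3). The variation of the weight in (O3) is Coleman's method \cite{Col}, \cite{KL}, and (O4) is the main theorem of \cite{BPS}.
\begin{itemize}
\item[(O1)] The Shimura variety of a given level is a union of components of a PEL moduli space. It has a smooth toroidal compactification $\mathcal X$, with boundary $D$, over the integers of a finite extension of $\Q_p$. The determinant $\underline\omega$ of the Hodge bundle descends to an ample bundle on the minimal compactification $\mathcal X^*$, and $M_\kappa=H^0(\mathcal X_{\C_p},\underline\omega^\kappa)$. We have $\underline\omega^m(-D)\simeq\Omega^{\rm top}_{\mathcal X}$. The direct image of $\cO(-D)$ on $\mathcal X^*$ commutes with reduction modulo $p$. The norm $\Vert f\Vert$ is the supremum norm on the ordinary locus. It can be computed from one $g$ in each component, for instance from the $g=\m(a)$ with $a\in\GL_m(\A_{K,f}^{S,p})$.
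\item[(O2)] For some $k_0=(p-1)p^{t_0}$, a power of the Hasse invariant lifts to $\h\in M_{k_0}$ with $\Vert\h-1\Vert<1$. Let $M_\kappa(\delta)$ be the Banach space of sections of $\underline\omega^\kappa$ on the locus $|\h|\geq p^{-\delta}$, which is the inverse image of an affinoid in $\mathcal X^*$. Put $M_\kappa^\dagger=\varinjlim_{\delta>0}M_\kappa(\delta)$. This space embeds into $q$-expansions and contains the classical forms of parahoric level at $p$. The cusp forms $S_\kappa^\dagger$ are those whose coefficients vanish for singular $T$. The union of the $\h^{-s}S_{sk_0}$ is dense in $S_0(\delta)$.
\item[(O3)] The Hecke operators act on $M_\kappa^\dagger$ and $S_\kappa^\dagger$. For small $\delta$, the operator $U$ increases the radius $\delta$ and is compact on $M_\kappa(\delta)$. We have $f'\cdot Uf=U({\rm Fr}(f')f)$ for $f'\in M_0^\dagger$, where ${\rm Fr}$ is the endomorphism of $M_0^\dagger$ given by the canonical subgroup of level two. If $M_{\kappa+sk_0}(\delta)$ is identified with $M_\kappa(\delta)$ by means of $\h^s$, the Hecke operators are analytic in $s$ near $0$. Thus the forms, or the cusp forms, of slope at most a given bound constitute a finite projective module over a small disc around $s=0$.
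\item[(O4)] An overconvergent eigenform whose weight is large compared with its slope is classical.
\end{itemize}

\begin{lemma}\label{L:conv}
Let $f_t\in M^\dagger_{\kappa+s_tk_0}$ have slope zero, where $s_t\to0$ in $\Z_p$. If the $q$-expansions of the $f_t$ converge uniformly, then $\h^{-s_t}f_t$ converges in $M_\kappa(\delta)$ to a form of slope zero.
\end{lemma}
\begin{proof}
Take a basis $b_1(s),\dots,b_r(s)$ of the slope zero part near $s=0$. We have $b_i(s_t)\to b_i(0)$ in $M_\kappa(\delta)$, the $q$-expansions of the $b_i(0)$ are linearly independent, and $\Vert\h^{s_t}-1\Vert\to0$. Hence the coordinates of $\h^{-s_t}f_t$ converge.
\end{proof}

\subsection{Siegel Eisenstein series}
Let $I_m(\xi,s)$ be the space of smooth functions $\f$ on $G_m(\A_F)$ with
\[
\f(\n(x)\m(a)g)=\xi(\det a)|\det a|_K^{s+m/2}\f(g),
\]
and let $E(\f)=\sum_{\gamma\in P_m(F)\backslash G_m(F)}\f(\gamma\,\cdot)$. For $\kappa>m$, let $\Eis^m_\kappa$ be the space of the $E(\f)$ with $\f\in I_m(\xi,\kappa-\frac m2)$ of weight $\kappa$ at infinity and spherical outside $S$. These series converge absolutely and are holomorphic. The Siegel operator, defined by ${\bf a}(T,g;\mathcal Sf)={\bf a}(\diag(0,T),g;f)$, maps $\Eis^m_\kappa$ to $\Eis_\kappa^{m-1}$.

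\begin{lemma}\label{L:limit}
Let $k\in\Z$ and let $E_t\in\Eis^m_{k+(p-1)p^t}$ have a common level. If their $q$-expansions converge uniformly, the limit belongs to $M_k^\dagger$ and has slope zero.
\end{lemma}
\begin{proof}
For $w\mid p$, the operator $H_w(X)$ acts on $\Eis^m_\kappa$ by $\prod_{i=0}^{m-1}(1-\xi(\varpi_w)p^iX)(1-\xi(\varpi_{\bar w})^{-1}p^{2\kappa-1-i}X)$. By (\ref{E:HU}), $\Vert UE_t-\zeta E_t\Vert\to0$ for a root of unity $\zeta$. Since $\Vert U\Vert\leq1$, the slope zero components $\lim_rU^{r!}E_t$ have the same limit as the $E_t$. Now apply Lemma \ref{L:conv}.
\end{proof}

Let $\cE_m$ be the space of all these limits for $k=n$, with varying level. It is stable under $G_m(F_S)$, and $\mathcal S\cE_m\subset\cE_{m-1}$.

To exhibit elements of $\cE_m$, we use sections supported in the big cell, following \cite[\S\,18]{Sh97} and \cite[\S\,2]{Chen}. Let $\Phi$ be a Schwartz function on $\Her_m(F_S)$ supported in the invertible matrices. Take at $S$ the section supported in the big cell whose $T$-th Whittaker integral is $\Phi(T)$. Its level does not depend on $\kappa$. Let $a\in\GL_m(\A_{K,f}^{S,p})$. By \cite{Sh82} and \cite[Theorem 13.6 and \S\,18]{Sh97}, a constant multiple of the resulting series has coefficient zero at $(T,\m(a))$ unless $T>0$, in which case the coefficient is
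\[
\Phi(T)\,{\rm N}_{F/\Q}(\det T)^{2\kappa-m}\,\xi(\det a^*)^{-1}|\det a|_K^{m-\kappa}\prod_{v\notin S}{\sf F}_v(a_v^*Ta_v,\,\xi(\varpi_v)q_v^{-2\kappa}).
\]
Here ${\sf F}_v(T,X)\in\Z[X]$ is the polynomial part of the Siegel series. It is zero if $T$ is not integral, has constant term $1$ if $T$ is integral, and equals $1$ if $T$ is unimodular. We have
\begin{align}
{\sf F}_v(\diag(1_N,T),X)&={\sf F}_v(T,q_v^NX)&&\mbox{for $N$ even},\label{E:red}\\
{\sf F}_v(T,X)&=(q_v^mX)^{{\rm ord}_v\det T}\,{\sf F}_v(T,q_v^{-2m}X^{-1})&&\mbox{for $v$ split}.\label{E:fe}
\end{align}
The first formula holds because the Siegel series interpolates local densities and a unimodular sublattice is an orthogonal summand. For the second see \cite[\S\,3]{Ike}. Apply (\ref{E:fe}) at $v\mid p$ and let $\kappa=k+(p-1)p^t$ with $t\to\infty$. The coefficients converge uniformly to
\begin{equation}\label{E:coef}
\Phi(T){\bf 1}_p(T)\,\xi_p(\det T)\<{\rm N}_{F/\Q}\det T\>^{2k-m}\,\xi(\det a^*)^{-1}|\det a|_K^{m-k}\prod_{v\notin S,\,v\nmid p}{\sf F}_v(a_v^*Ta_v,\,\xi(\varpi_v)q_v^{-2k}).
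\end{equation}
After equalizing weights by powers of $\h$, (O1) shows that the whole $q$-expansions converge. We denote the limit by $\bE_k^m(\Phi)\in M_k^\dagger$.

\begin{prop}\label{P:center}
Every element of $\cE_{2n}$ is the $q$-expansion of a classical holomorphic Eisenstein series $E(\f)$, where $\f\in I_{2n}(\xi,0)$ is parahoric-invariant above $p$ and spherical at the other finite places outside $S$.
\end{prop}
\begin{proof}
Let $m=2n$ and $v\mid p$. The local representations $I_{m,v}(\xi^{-c},0)$ and $I_{m,v}(\xi,0)$ of $\GL_{2m}(F_v)$ are unitarily induced, hence irreducible, and there is an isomorphism $\mathcal M$ from the first to the second. For invertible $T$, the Whittaker functionals $W_T$ are unique up to scalars \cite{KS}, so we can scale $\mathcal M$ to have $W_1\circ\mathcal M=W_1$. Every invertible $T$ has the form $a^*a$, and on $I_{m,v}(\xi,0)$ we have
\[
W_{a^*a}(\f)=\xi(\det a^*)|\det a|_K^{-m/2}W_1(\m(a)\f).
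\]
Comparing with the same formula for $\xi^{-c}$, we get $W_T\circ\mathcal M=\xi_v(\det T)W_T$. Let $\f_v$ be the image under $\mathcal M$ of the parahoric-invariant section supported in the big cell. Then $W_T(\f_v)$ is $\xi_v(\det T)$ for integral $T$ and zero otherwise.

Take these $\f_v$ above $p$, the section attached to $\Phi$ at $S$, and the section of weight $n$ at infinity. Siegel Eisenstein series are holomorphic at $s=0$ \cite{Tan}. At elements with trivial $S$-component, only invertible $T$ contribute, and the coefficients are products of local Whittaker integrals. The archimedean formula of \cite{Sh82} remains valid at $2\kappa=m$. The unramified normalizing factor is a product of partial $L$-values at integers $\geq1$ of non-trivial characters, so it is finite and non-zero. Hence $E(\f)$ is holomorphic of weight $n$ and has the coefficients (\ref{E:coef}) with $k=n$, up to a non-zero constant. By (O1) and (O2), it is a multiple of $\bE_n^{2n}(\Phi)$, which is non-zero if $\Phi(1)\neq0$.

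By our assumption on $\xi$, the representation $I_S=\bigotimes_{v\in S}I_{m,v}(\xi,0)$ is irreducible \cite{KS}. So the translates of $E(\f)$ span a copy of $I_S$ in $\cE_{2n}$, which consists of series of the asserted kind. On the other hand, linearly independent elements of $\cE_{2n}$ fixed by $\mathcal K_S$ are limits of linearly independent elements of $\Eis^m_\kappa$ fixed by $\mathcal K_S$. Thus $\dim\cE_{2n}^{\mathcal K_S}\leq\dim I_S^{\mathcal K_S}$, and the copy of $I_S$ is all of $\cE_{2n}$.
\end{proof}

\section{Pullbacks and central values}\label{S:tower}

Let $\Pi$ be an isobaric representation of $\GL_{2n}(\A_K)$ whose cuspidal summands are conjugate self-dual of even rank. We assume:
\begin{itemize}
\item[(P1)] $\Pi$ is unramified outside $S$. It is the parameter, in the sense of \cite{Mok}, of a cuspidal representation $\sigma$ of $G_n(\A_F)$ generated by a holomorphic form of weight $n$ of some level. In particular, its archimedean exponents are $\pm\frac12,\dots,\pm\frac{2n-1}2$.
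\item[(P2)] For $w\mid p$, the Satake parameters of $\Pi_w$ are distinct.
\end{itemize}
Let $r$ be the Galois representation of $\Pi^\vee$. It has Hodge--Tate weights $0,\dots,2n-1$ and $r^c\simeq r^\vee(1-2n)$. For $w\mid p$, choose a set $I_w$ of $n$ eigenvalues of $\varphi$ on $\Dc(r|_{G_{K_w}})$ such that
\begin{equation}\label{E:noncrit}
\mbox{the sum of the eigenspaces for $I_w$ is a complement of ${\rm Fil}^n$},\qquad I_{\bar w}=\{p^{2n-1}\beta^{-1}\mid\beta\notin I_w\}.
\end{equation}
This is possible: the eigenvectors form a basis, and by duality the first condition at $w$ implies the one at $\bar w$.

\subsection{The tower}
For $j\geq0$, let $\res$ be the restriction from $G_{2n+j}$ to $G_{n+j}\times G_n$. It maps $\cE_{2n+j}$ into $M_n(\delta)\widehat\otimes M_n(\delta)$, for suitable levels and radii. The coefficient of $\res E$ at $(T_1,T_2)$ is the sum over $B$ of the coefficients of $E$ at $\left(\begin{smallmatrix}T_1&B\\B^*&T_2\end{smallmatrix}\right)$. Put $\nu_w=\xi(\varpi_w)\xi(\varpi_{\bar w})^{-1}$.

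\begin{lemma}\label{L:Hecke}
On $\res(\cE_{2n+j})$, for split $w$ not above $S$, we have
\begin{align*}
H_w(X)\otimes1&=(1\otimes H_{\bar w}(\nu_wX))\prod_{b=0}^{j-1}(1-\xi(\varpi_w)q_w^{n+b}X)(1-\xi(\varpi_{\bar w})^{-1}q_w^{n-1-b}X)&&(w\nmid p),\\
U_w(X)\otimes1&=(1\otimes U_{\bar w}(\nu_wX))\prod_{b=0}^{j-1}(1-\xi(\varpi_w)p^{n+b}X)&&(w\mid p).
\end{align*}
\end{lemma}
\begin{proof}
Let $Q\subset G_{n+j}$ be the parabolic subgroup with Levi factor ${\rm R}_{K/F}\GL_j\times G_n$. The group $G_{n+j}\times G_n$ has a dense orbit on $P_{2n+j}\backslash G_{2n+j}$ (cf.\ \cite[\S\,2]{Sh97}). The stabilizer consists of the pairs $(y,g^\flat)$, where $y\in Q$ has Levi component $(a,g)$ and $\flat$ is conjugation by $\diag(1_n,-1_n)$. In weight $\kappa$, the inducing character restricts to $\xi(\det a)|\det a|_K^\kappa\,\xi(\det g)$. Thus restriction to this orbit embeds the local degenerate principal series into
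\[
{\rm Ind}_Q^{G_{n+j}}\big(\xi|\det|_K^{\kappa-n-j/2}\otimes C^\infty(G_n(F_v))\big),
\]
where the factor $G_n$ of the Levi acts by left translation twisted by $\xi\circ\det$, and the second copy of $G_n$ acts by right translation. The Satake isomorphism now gives, on $\res(\Eis_\kappa^{2n+j})$, the first identity with $q_w^{2\kappa-1-n-b}$ in place of $q_w^{n-1-b}$. This holds for $w\mid p$ as well. We pass to the limit, using (\ref{E:t}) and (\ref{E:HU}) when $w\mid p$.
\end{proof}

By (\ref{E:refine}) and (\ref{E:noncrit}), the representation $\sigma\otimes\xi\circ\det$ contains a holomorphic eigenform $f_0$ of weight $n$, of parahoric level at $p$, on which
\[
H_{\bar w}(\nu_wX)=\det(1-r(\Frob_w)X)\quad(w\nmid p),\qquad U_{\bar w}(\nu_wX)=\prod_{\beta\in I_w}(1-\beta X)\quad(w\mid p).
\]
Consider the algebra generated by the $t_{w,i}$ and all spherical Hecke operators outside $S$ and $p$. Let $e$ be the projector of the space $M_n^\dagger$ for $G_n$ onto the generalized eigenspace containing $f_0$. By (O3), $e$ is continuous, has finite rank at each level, and is compatible with change of level. We define
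\[
\Theta_j=(1\otimes e)\,\res(\cE_{2n+j}).
\]

\begin{lemma}\label{L:bottom}
If $L(\frac12,\Pi\otimes\xi)=0$, then $\Theta_0=0$.
\end{lemma}
\begin{proof}
Let $E\in\cE_{2n}$. By Proposition \ref{P:center}, $\res E$ is a finite sum of products of classical forms of weight $n$. We decompose the second factors into generalized eigenvectors for the spherical Hecke algebra outside $S$ and $p$. Only the component with the eigenvalues of $f_0$ can survive $e$.

This component is cuspidal. Indeed, on the constant terms of a holomorphic form of weight $n$ along the parabolic subgroup with Levi factor ${\rm R}_{K/F}\GL_1\times G_{n-1}$, the factor $\GL_1$ acts with normalized exponent $n-\frac{2n-1}2=\frac12$. Hence every system of eigenvalues occurring modulo cusp forms is non-tempered, whereas $\Pi$ is tempered.

It therefore suffices to show that $\res E$ is orthogonal, in the second variable, to each cuspidal representation $\tau$ nearly equivalent to $\sigma\otimes\xi\circ\det$. Extend $\f$ to a flat section. By the doubling method \cite{PSR}, the pairing is given by
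\[
L^{S'}(s+\tfrac12,\Pi\otimes\xi)\prod_{i=0}^{2n-1}L^{S'}(2s+2n-i,\xi|_{\A_F^\times}\eta^i)^{-1}
\]
times local zeta integrals at $S'=S\cup\{v\mid p\infty\}$. By \cite[Theorem 2.5.2]{Mok}, all local components of $\tau$ are tempered. So the local integrals converge absolutely near $s=0$ \cite[Lemma 7.2]{Yam}, and the pairing vanishes at $s=0$.
\end{proof}

\subsection{Non-vanishing of the tower}
For even $N$, a Schwartz function $\phi$ on ${\rm M}_{N,n}(K_S)$, and $h\in{\rm U}(1_N)(\A_{F,f}^{S,p})$, let $\theta_{\phi,h}$ be the theta series of weight $N/2$ on $G_n$ with
\[
{\bf a}(T,\m(a);\theta_{\phi,h})=|\det a|_K^{N/2}\sum_B\phi(B).
\]
The sum is over the $B\in{\rm M}_{N,n}(K)$ such that $B^*B=T$ and $h^{-1}Ba$ is integral outside $S$. The next lemma follows B\"ocherer's solution \cite{Bo} of the basis problem.

\begin{lemma}\label{L:basis}
If $N>4n$, every cusp form of weight $N/2$, of any level, is a linear combination of the $\theta_{\phi,h}$.
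\end{lemma}
\begin{proof}
Let $s=N/2-n>n$. For $v\in S$, the representation $I_{2n,v}(1,s)$ is irreducible \cite{KS}, so all its elements are Siegel--Weil sections. Let $\f\in I_{2n}(1,s)$ be spherical outside $S$ and of weight $N/2$. By the Siegel--Weil formula \cite{Weil} and weak approximation, $\res E(\f)$ is a sum of products $\theta_{\phi,h}\otimes\theta_{\phi',h}$. Let $f$ be a cuspidal eigenform of weight $N/2$, and choose $\f_S$ supported in a small neighborhood of the base point of the dense orbit. Then the integral of $\res E(\f)$ against $\bar f$ in the second variable unfolds to a multiple of $g\mapsto\overline{f(g^\flat)}$. The multiple is non-zero, because the Euler products converge absolutely and the archimedean integral is the square norm of a lowest weight matrix coefficient. The forms $\overline{f(g^\flat)}$ span the cusp forms.
\end{proof}

\begin{prop}\label{P:top}
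We have $\Theta_j\neq0$ for some $j$.
\end{prop}
\begin{proof}
Since $S$ generates the narrow class group, there is a compact open set $C\subset F_S^\times$ with the following property: for each $a_1\in(\A_{K,f}^{S,p})^\times$, some totally positive $x\in F\cap C$ makes $xa_1\bar a_1$ a unit outside $S$. Let $\Phi'$ be the characteristic function of a compact open set of invertible matrices in $\Her_n(F_S)$ which contains $\diag(C,1_{n-1})$. Put $\bE_k=\bE_k^n(\Phi')$. By (\ref{E:coef}), $\Vert\bE_n\Vert=1$ and the reduction $\bar\bE$ of $\bE_n$ is non-zero on every component. We fix a level for $f_0$ and all $\bE_k$, and assume that all $\Theta_j$ vanish.

\emph{Step 1.} Let $N>4n$ be even, and let ${\bf 1}_*$ be the characteristic function of a small neighborhood of $1_N$. Define a Schwartz function on $\Her_{N+n}(F_S)$ by
\[
\Phi\begin{pmatrix}T_1&B\\B^*&T_2\end{pmatrix}={\bf 1}_*(T_1)\,\phi(B)\,\Phi'(T_2-B^*T_1^{-1}B).
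\]
If $T_1=1_N$ and $B$ is integral at $v$, this matrix is equivalent over $\cO_v$ to $\diag(1_N,T_2-B^*B)$. By (\ref{E:red}) and (\ref{E:coef}), the Fourier coefficient of $\res\,\bE_n^{N+n}(\Phi)$ at $(1_N,\m(h))$ in the first variable is therefore $\xi(\det h)\,\theta_{\phi,h}\,\bE_{n-N/2}$. As $\Theta_{N-n}=0$, Lemma \ref{L:basis} gives
\[
e(f\,\bE_{n-N/2})=0\qquad(f\in S_{N/2}).
\]

\emph{Step 2.} Let $f\in S_{sk_0}$. We apply Step 1 to $f\h^{p^t-s}$ for large $t$. By (\ref{E:coef}) and Lemma \ref{L:conv}, $\h^{p^t}\bE_{n-k_0p^t}$ tends to $\bE_n$ in $M_n(\delta)$. Hence $e(\h^{-s}f\,\bE_n)=0$, and $e(S_0^\dagger\bE_n)=0$ by (O2). Since $e$ commutes with $U$, it annihilates
\[
\mathcal N=\sum_{i\geq0}U^i(S_0^\dagger\,\bE_n),
\]
which is an $M_0^\dagger$-submodule of $S_n^\dagger$ by (O3). We show that $\mathcal N=S_n^\dagger$. This contradicts $ef_0=f_0$.

\emph{Step 3.} Let $Y$ be the ordinary locus in the special fibre of $\mathcal X$. Choose $q=p^{2l}$ so that $\bar\bE$, the components of $Y$, and a cusp on each component are defined over $\F_q$, and so that $\m(p^l)$ fixes these cusps. Over $\F_q$, put
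\[
R=H^0(Y,\cO),\qquad J=H^0(Y,\cO(-D)),\qquad\Omega=H^0(Y,\underline\omega^n(-D))=H^0(Y,\Omega_Y^{\rm top}).
\]
The map $Y\to{\rm Spec}\,R$ is proper and is an isomorphism outside $V(J)$. Hence $\Omega$ is a finite $R$-module. Let $\mathcal C$ be the $2l$-th power of the Cartier operator on $\Omega$. It replaces the coefficient at $T$ by the coefficient at $qT$, so it is the reduction of $U^l$ by (\ref{E:t}). Consider the $R$-submodule $\Omega'=\sum_i\mathcal C^i(J\bar\bE)$.

Near a geometric point outside $D$, write $\bar\bE$ as a power series in local coordinates $x_1,x_2,\dots$ times $dx$. Some monomial $\prod x_k^{a_k}$ has non-zero coefficient. If $q^i>\max a_k$, then $\mathcal C^i(\prod x_k^{q^i-1-a_k}\bar\bE)$ does not vanish at the point. Thus $\Omega/\Omega'$ is supported in $V(J)$, that is, $J^a\Omega\subset\Omega'$ for some $a$.

Now let $f\in\Omega$, and let $u\in J$ be $f^{p-1}$ divided by the $n$-th power of the Hasse invariant. The form $f\,u^{(q^i-1)/(p-1)}$ has the $q$-expansion of $f^{q^i}$, so $\mathcal C^i$ maps it to $f$. For large $i$ it lies in $J^a\Omega\subset\Omega'$. Hence $f\in\Omega'$, and $\Omega'=\Omega$.

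By (O1), the elements of $J$ lift to $S_0^\dagger$. So $\mathcal N$ contains finitely many forms whose reductions generate $\Omega$. By Nakayama's lemma they generate the coherent sheaf of cusp forms of weight $n$ on the ordinary locus of $\mathcal X^*$. By the maximum principle they also generate it on the affinoid $|\h|\geq p^{-\delta}$ for all small $\delta$. Therefore $\mathcal N=S_n^\dagger$.
\end{proof}

\subsection{The first occurrence}
For $j\geq1$ and $w\mid p$, put
\[
\mathcal A=\{\xi\varepsilon^{-n-b}\mid0\leq b<j\},\quad\mathcal B=\{\xi^{-c}\varepsilon^{1-n+b}\mid0\leq b<j\},\quad I_w^+=I_w\cup\{\xi(\varpi_w)p^{n+b}\mid0\leq b<j\}.
\]
Let $\rho_0$ be the direct sum of $r$ and the characters in $\mathcal A\cup\mathcal B$.

\begin{prop}\label{P:cusp}
Assume $L(\frac12,\Pi\otimes\xi)=0$. For some $j\geq1$, there is a non-zero $\Psi\in S_n^\dagger$ on $G_{n+j}$ on which $H_w(X)=\det(1-\rho_0(\Frob_w)X)$ for split $w$ not above $S$ or $p$, and $U_w(X)=\prod_{\beta\in I_w^+}(1-\beta X)$ for $w\mid p$.
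\end{prop}
\begin{proof}
Let $j$ be minimal with $\Theta_j\neq0$. It exists by Proposition \ref{P:top}, and $j\geq1$ by Lemma \ref{L:bottom}. Let $E\in\cE_{2n+j}$ with $(1\otimes e)\res E\neq0$, and consider the coefficient at $(T_1,g)$ in the first variable, with $T_1$ singular. After changing $g$, we may assume $T_1=\diag(0,T_1')$. Every positive semi-definite matrix with upper left block $T_1$ then has zero first row. By the Iwasawa decomposition of $g$ outside $S$, the coefficient is a multiple of a coefficient of $(1\otimes e)\res\,\mathcal S(g_SE)\in\Theta_{j-1}$. Hence it is zero.

The contractions of $(1\otimes e)\res E$ with linear forms in the second variable therefore make up a non-zero finite-dimensional subspace of $S_n^\dagger$. By Lemma \ref{L:Hecke}, this subspace is Hecke stable and has the stated system as its only system of generalized eigenvalues. We take an eigenvector in it.
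\end{proof}

\section{Proof of main results}\label{S:proofs}

\subsection{Selmer classes from central zeros}\label{SS:converse}
The notation is that of \S\,\ref{S:tower}. We write $\Dr$ for the $(\varphi,\Gamma)$-module over the Robba ring at a place $w\mid p$, and $t$ for the usual element $\log(1+T)$ of that ring. Let $\cD_w^+(r)\subset\Dr(r)$ be the saturated submodule attached to the eigenspaces for $I_w$, and put $\cD_w^+(\xi\varepsilon^i)=\Dr(\xi\varepsilon^i)$. Let $\mathcal G$ be the Galois group of the maximal extension of $K$ unramified outside $S$ and $p$. For $x=r$ or $x=\xi\varepsilon^i$, and for a character $b$ of $\mathcal G$, put
\[
\Sel(x,b)=\ker\Big(H^1(\mathcal G,\Hom(x,b))\longrightarrow\bigoplus_{w\mid p}H^1\big(\Hom(\cD_w^+(x),\Dr(b))\big)\Big).
\]

\begin{thm}\label{T:converse}
If $\Sel(r,\xi^{-c}\varepsilon^i)=0$ and $\Sel(\xi\varepsilon^{i'},\xi^{-c}\varepsilon^i)=0$ for all $i,i'\in\Z$, then $L(\frac12,\Pi\otimes\xi)\neq0$.
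\end{thm}
\begin{proof}
We adapt the lattice constructions of \cite{SU} and \cite{BC}. Suppose the central value vanishes. Let $\Psi$ be as in Proposition \ref{P:cusp}, and put $m=n+j$. At each $w\mid p$, the $2m$ eigenvalues of $\varphi$ on $\Dc(\rho_0)$ are distinct, by (P2) and by comparing complex absolute values. In particular, $\rho_0$ is multiplicity free.

\emph{Step 1: the family.} By (O3), the Hecke algebra of cusp forms of bounded slope is finite and torsion-free over a disc of weights around $n$. So the eigenvalues of $\Psi$ extend over a smooth affinoid curve $Z$, defined over a finite extension of $\Q_p$, with a non-constant weight function $\kappa$ and a point $z_0$ corresponding to $\Psi$. By (O4), classical cuspidal points of arbitrarily large weight accumulate at $z_0$. We freely replace $Z$ by a connected neighborhood of a point above $z_0$ in a finite cover. Then $U_w(X)=\prod_{i=1}^m(1-\beta_{w,i}X)$ with $\beta_{w,i}\in\cO(Z)^\times$.

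Let $z$ be classical of large weight $\kappa$. Since the valuations of the $\beta_{w,i}(z)$ are bounded, the two sets
\begin{equation}\label{E:eigen}
\{\beta_{w,i}(z)\}_i,\qquad\{p^{2\kappa-1}\beta_{\bar w,i}(z)^{-1}\}_i
\end{equation}
are unlinked. The local component of the automorphic representation at $w$ is therefore the irreducible induction of two unramified representations of $\GL_m$, and it is unramified. By \cite[Theorem 2.3.3]{ACC} and the conditions on $S$, there is a semisimple representation of $\mathcal G$ whose Frobenius elements have the reciprocal characteristic polynomials $H_w(X)$. At $w\mid p$ it is crystalline, with eigenvalues (\ref{E:eigen}) and Hodge--Tate weights $0,\dots,m-1,2\kappa-m,\dots,2\kappa-1$. By \cite[Proposition 7.1.1]{Che} and \cite[Lemma 7.8.11]{BC}, there is a free $\cO(Z)$-module $\mathcal R$ with continuous $\mathcal G$-action which specializes to these representations at almost all such $z$. Its fibre at $z_0$ has semisimplification $\rho_0$.

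Let $\cO$ be the rigid local ring at $z_0$. It is a henselian discrete valuation ring, with uniformizer $y$. The image of $\cO[\mathcal G]$ in ${\rm End}(\mathcal R_\cO)$ contains an idempotent $\epsilon$ acting by $0$ on the characters in $\mathcal B$ and by $1$ on the other constituents of $\rho_0$. Put
\[
\Lambda'=\cO[\mathcal G]\,\epsilon\,\mathcal R_\cO,\qquad\Lambda=\Lambda'+y^N\mathcal R_\cO,\qquad\Lambda''=\Lambda/\Lambda',
\]
with $N$ so large that $\Lambda''$ is torsion-free. We spread these modules out over $Z$, and denote reduction modulo $y$ by a bar. By construction, $\bar\Lambda'$ has no quotient in $\mathcal B$, and all constituents of $\bar\Lambda''$ are in $\mathcal B$.

\emph{Step 2: crystalline periods.} This is a form of Kisin's interpolation \cite{Kis}. Fix $w\mid p$. At classical points the weights are non-negative, so $\Dr(\Lambda_z)^{\Gamma,\,\varphi=\beta_{w,i}(z)}\neq0$. The $(\varphi,\Gamma)$-cohomology of a family is computed by a perfect complex in degrees $[0,2]$ which commutes with base change \cite[Theorems 4.4.3 and 4.4.5]{KPX}. Hence there are non-zero $e_i\in\Dr(\Lambda)^\Gamma$ with $\varphi e_i=\beta_{w,i}e_i$. Dividing by powers of $y$, we may assume $\bar e_i\neq0$. At classical points, $\wedge^m\Lambda_z$ has weights at least $\binom m2$, so $e_1\wedge\dots\wedge e_m$ is divisible by $t^{\binom m2}$ there. By density the same is true over $Z$, and hence at $z_0$.

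For a subquotient $W$ of $\bar\Lambda$, let $D^+(W)\subset\Dc(W)$ be the sum of the generalized eigenspaces for $I_w^+$, with the induced filtration. Let $t_H(W)$ be the sum of the jumps of this filtration. We have just shown
\[
\dim D^+(\bar\Lambda)\geq m,\qquad t_H(\bar\Lambda)\geq\tbinom m2 .
\]
The functor $D^+$ is left exact, and its dimensions on the constituents of $\rho_0$ add up to $m$. So it is exact on subquotients of $\bar\Lambda$. Then $t_H$ is subadditive in short exact sequences, with equality exactly when the surjection on $D^+$ is strict. By (\ref{E:noncrit}), the values of $t_H$ on the constituents add up to $\binom n2+\sum_{b<j}(n+b)=\binom m2$. Hence all these surjections are strict.

Now let $0\to b\to W\to x\to0$ be a subquotient of $\bar\Lambda$, with $b\in\mathcal B$ and $x\notin\mathcal B$ irreducible. As $D^+(b)=0$, the map $D^+(W)\to D^+(x)$ is an isomorphism of filtered $\varphi$-modules. By Berger's equivalence \cite{Ber}, the corresponding saturated submodule of $\Dr(W)$ maps isomorphically onto that of $\Dr(x)$. This holds for every $w\mid p$. Since $x$ is in $\mathcal A$ or is a direct summand of $r$, the class of $W$ lies in one of the Selmer groups of the theorem. So $W$ splits.

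\emph{Step 3: the contradiction.} By Step 2, in a Jordan--H\"older series of $\bar\Lambda'$ we can move any member of $\mathcal B$ upwards past a constituent not in $\mathcal B$. Since $\bar\Lambda'$ has no quotient in $\mathcal B$, it has no constituent in $\mathcal B$. Thus $\Lambda''$ has rank $j\geq1$. The image of $e_i$ in $\Dr(\Lambda'')$ is zero, since otherwise division by a power of $y$ would give a non-zero element of $D^+(\bar\Lambda'')=0$.

Hence, at a classical point $z$ near $z_0$, the eigenvalues of $\varphi$ on $\Dc(\Lambda_z'')$ all belong to the second set in (\ref{E:eigen}). It follows that $\det\Lambda''_z$ has Hodge--Tate weight at least $j(2\kappa-C)$ at \emph{every} $w\mid p$, with $C$ independent of $z$. As it comes from an algebraic Hecke character, its value at $\Frob_u$, for a split place $u$ not above $S$ or $p$, has complex absolute value at least $q_u^{j(2\kappa-C)}$. But this value is a product of $j$ numbers $q_u^{\kappa-1/2}\alpha$, where the $\alpha$ are Satake parameters of a unitary representation of $\GL_{2m}(K_u)$. These satisfy $|\alpha|\leq q_u^{m-1/2}$. Hence $2\kappa-C\leq\kappa+m-1$, which is false for large $\kappa$.
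\end{proof}

\subsection{Proof of Theorem \ref{T:main}}
We need the following result, to be proved in \S\,\ref{S:Selmer}. Let $S_0$ be the set of all places of $F$ above finitely many primes different from $p$. Assume $S_0$ generates the class group and contains the finite places ramified in $K/F$. Let $L/\Q_p$ be finite. Let $\mathcal V$ be a finite set of pairs $(V,u)$, where $u\in\{1,2\}$ and $V$ is a continuous representation of $G_F$ over $L$, unramified outside $S_0$, $p$, and $\infty$, whose reduction $\bar V$ is absolutely irreducible. Assume
\begin{equation}\label{E:local}
H^0(F_v,\bar V(i))=H^2(F_v,\bar V(i))=0\qquad(i\in\Z,\ v\in S_0\mbox{ or }v\mid p).
\end{equation}
Suppose we are given subspaces $\cL_v(V,i)\subset H^1(F_v,V(i))$ for $v\mid p$ and $i\in\Z$ such that
\begin{equation}\label{E:balanced}
\sum_{v\mid p}\dim\cL_v(V,i)\leq\sum_{v\mid\infty}\min_\pm\dim V^{c_v=\pm1}.
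\end{equation}

\begin{prop}\label{P:Selmer}
There exist a prime $\ell_0$, a finite order character $\chi_0$ unramified outside $\ell_0\infty$, an integer $a\geq1$, and a set of positive density of primes $\q$ of $F$, of degree one and split in $K$, with the following property. For each $\q$ there is a character $\chi_\q$ of order $p^a$ and conductor $\q$ such that $\chi=\chi_0\chi_\q$ satisfies:
\begin{itemize}
\item[(1)] $\chi$ is trivial at $S_0$ and above $p$, and $\chi^4$ is ramified at $\q$ and at all places above $\ell_0$.
\item[(2)] For all $(V,u)\in\mathcal V$ and all $i\in\Z$, a class in $H^1(F,V(i)\otimes\chi^{-u})$ is zero if it is unramified outside $S_0\cup\{\q\}\cup\{v\mid p\ell_0\infty\}$ and lies in $\cL_v(V,i)\otimes_LL(\chi)$ for all $v\mid p$.
\end{itemize}
\end{prop}

We now prove the theorem. Goodness is preserved by finite order twists unramified above $p$, and such twists realize all signatures. After adding them to our list, we may ignore the signature. We describe the construction for one member $\pi$ of the list. It is carried out for all members with the same $K$, $S_0$, and $\chi_1$, taking for $\mathcal V$ the union of the sets obtained.

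\subsubsection{Filling the gaps in the weight}
Choose $n$ with $a_{1,v}<n$ for all $v\mid\infty$. We construct cuspidal representations $\tau_1,\dots,\tau_{n-d}$ of $\GL_2(\A_F)$, satisfying (A) and (B) with the same $\omega$ and having $(p,\iota)$ as a good prime, such that
\[
\pi^\sharp=\pi\boxplus\tau_1\boxplus\dots\boxplus\tau_{n-d}
\]
has exponents $\pm\frac12,\dots,\pm\frac{2n-1}2$ at all real places and distinct Satake parameters at all $v\mid p$.

Let $K'/F$ be a CM extension split above $p$, with quadratic character $\eta'$. One of $\omega$ and $\omega\eta'$ is totally even, and extends to a finite order character $\mu'$ of $K'$ unramified above $p$. Take Hecke characters $\psi_i$ of $K'$, unramified above $p$, which restrict to $\eta'$ and have the missing exponents. Let $\tau_i$ be the automorphic induction of $\psi_i\mu'$. For a prime $\ell\neq p$, the places above $p$ have infinite order in the ring class group of conductor $\ell^\infty$. So we may twist the $\psi_i$ one after another by ring class characters of $\ell$-power order whose values at these places have large order. This makes the Satake parameters distinct and the reductions of the $\rho_{\tau_i}$ absolutely irreducible.

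\subsubsection{Descent to ${\rm U}(n,n)$}
Choose $K_0$ split at $p$ and ramified at a prime where $F$ and $\pi^\sharp$ are unramified. Define a character $\mu$ of $K$ in the same way as $\mu'$, and put $\Pi=\pi^\sharp_K\otimes\mu^{-1}$. Its summands are cuspidal and conjugate self-dual. They are conjugate symplectic, because their exponents are distinct and lie in $\Z+\frac12$ \cite[Corollary 2.5.5]{Mok}.

In the packet of $\Pi$, take the generic member at each finite place and the holomorphic discrete series, which has weight $n$, at each real place. Order the exponents decreasingly. Up to a common sign, the character of the local component group attached to the holomorphic discrete series takes the value $(-1)^{i-1}$ at the $i$-th exponent for $i\leq n$, and $(-1)^i$ for $i>n$ \cite[Th\'eor\`eme 1.1]{MR1}. The values at $i$ and $2n+1-i$ are equal, and the exponents of each summand of $\Pi$ form a union of such pairs. So this character is trivial on the global component group. By \cite[Theorem 2.5.2]{Mok}, the chosen representation occurs in the discrete spectrum. It is cuspidal, being tempered at infinity. Thus (P1) and (P2) hold for large $S$.

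\subsubsection{Local conditions}
Let $\rho$ be one of $\rho_\pi,\rho_{\tau_i}$, and let $v\mid p$. The space $\Dc(\rho^\vee)$ carries a symmetric or alternating form. The middle step of its filtration is Lagrangian, and by regularity the eigenvectors of $\varphi$ form a hyperbolic basis. Any Lagrangian subspace is transverse to some coordinate Lagrangian subspace. Choose such a coordinate subspace, and let $\cD_v(\rho)\subset\Dr(\rho^\vee)$ be the corresponding saturated submodule.

The representation $r$ is the sum of Tate twists of the $\rho^\vee|_{G_K}\otimes\mu$. We use the $\cD_v(\rho)$ to define $I_w$ at both places $w$ above $v$. Transversality gives the first condition in (\ref{E:noncrit}), and the Lagrangian property gives the second.

Let $\xi=\mu\cdot\chi\circ{\rm N}_{K/F}$, with $\chi$ of finite order and unramified above $p$. Since $\mu\mu^c=\omega|_{G_K}$, the representation $\Hom(r,\xi^{-c}\varepsilon^i)$ is a sum of Tate twists of the $\rho\otimes\omega^{-1}\chi^{-1}$ restricted to $G_K$. Likewise, $\Hom(\xi\varepsilon^{i'},\xi^{-c}\varepsilon^i)$ is a Tate twist of $\omega^{-1}\chi^{-2}|_{G_K}$. The local conditions at $w$ and $\bar w$ agree. By Shapiro's lemma, the groups in Theorem \ref{T:converse} are therefore sums of Selmer groups over $F$ of Tate twists of
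\begin{equation}\label{E:list}
\rho\otimes\omega^{-1}\eta^k\chi^{-1},\qquad\omega^{-1}\eta^k\chi^{-2}\qquad(k=0,1).
\end{equation}
For the second type, the local condition at $v\mid p$ is zero. For the first, it is the image of $H^1$ of a twist of the annihilator of $\cD_v(\rho)$. This $(\varphi,\Gamma)$-module is crystalline of odd weight, so its $H^0$ and $H^2$ vanish and its $H^1$ has dimension $\frac12\dim\rho$. Complex conjugations have trace zero on $\rho$ \cite{CL}. Hence (\ref{E:balanced}) holds in both cases.

\subsubsection{Choice of the character}
Enlarge $S_0$ so that it satisfies the conditions on $S$ in \S\,\ref{SS:notation} and contains the ramification of $\pi^\sharp$ and $\mu$. For each prime $\ell$ below $S_0$, take a Dirichlet character of $\ell$-power conductor and of large $\ell$-power order. Let $\chi_1$ be their product, composed with the norm. Modulo $p$, it has large order on the inertia groups at $S_0$ and on the Frobenius elements above $p$. Consequently the representations (\ref{E:list}) with $\chi=\chi_1$ satisfy (\ref{E:local}), and $\mu^2\chi_1^4$ is ramified on $F_v^\times$ for $v\in S_0$.

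Let $\mathcal V$ consist of these representations, with $u=1$ for the first type and $u=2$ for the second. Apply Proposition \ref{P:Selmer}, and put
\[
\chi_*=\chi_1\chi_0,\qquad\chi=\chi_*\chi_\q,\qquad S=S_0\cup\{v\mid\ell_0\}\cup\{\q\}.
\]
By (1), the pair $(S,\xi)$ satisfies the conditions in \S\,\ref{SS:notation}. By (2) and Theorem \ref{T:converse},
\[
L(\tfrac12,\pi^\sharp\otimes\chi)\,L(\tfrac12,\pi^\sharp\otimes\chi\eta)=L(\tfrac12,\Pi\otimes\xi)\neq0 .
\]
All factors are entire, so $L(\frac12,\pi\otimes\chi)\neq0$. This proves Theorem \ref{T:main}.

\subsection{Proof of Corollary \ref{C:main} and Theorem \ref{T:sym}}\label{SS:good}
We first show that finitely many representations satisfying (1) have a common good prime. By \cite[Proposition 5.3.2]{BLGGT}, irreducibility implies residual irreducibility for $p$ in a set of density one. Fix an auxiliary prime $\ell$. Since the Hodge--Tate weights are distinct, the identity component of each $\ell$-adic monodromy group contains elements with distinct eigenvalues. This component lies in a connected similitude group, so distinct eigenvalues pair off as in the definition of regularity. By Chebotarev's theorem, the places with Frobenius in the identity component at which $\pi_v$ is not regular have density zero. Hence, among the primes splitting completely in $F$ and in the fields cut out by the component groups, all but a set of density zero are good. This proves (1).

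Condition (2) implies (1) by \cite[Corollary B]{TY}, applied after a quadratic base change split at the given place. Condition (3) implies (1) by \cite{Hui} for $d\leq3$, and by \cite{FW} and \cite[Theorem 1.2]{Dai} in the other cases.

For (4), we use \cite[Theorem 1.7]{PT}. It provides a CM or totally real field $M$ such that $\rho_{\pi,\iota}$ is irreducible whenever the places of $M$ above $p$ are invariant under conjugation, for $p$ outside a set of density zero. The primes whose Frobenius in the Galois closure of $MF$ is complex conjugation have this property and split completely in $F$. Under (4), all but a set of density zero of them are good.

In Theorem \ref{T:sym}, the $\Sym^{2i-1}\pi$ are cuspidal automorphic by \cite{NT}, and they satisfy (A) and (B). They satisfy (1), because the monodromy group of a non-CM form contains ${\rm SL}_2$. So Theorem \ref{T:main} applies to them simultaneously.

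\subsection{Proof of Theorem \ref{T:DC}}
The CM case is known \cite[Remark 1.4]{Chen}. Let $\pi$ be non-CM. By \S\,\ref{SS:good} and Theorem \ref{T:main}, there is $\chi'$ with the signature of $\chi$ such that both factors on the right-hand side of
\[
L(s,\pi\times\pi\times\pi\otimes\chi')=L(s,\pi,\Sym^3\otimes\chi')\,L(s,\pi\otimes\chi'\omega_\pi)^2
\]
are non-zero at $s=\frac12$. As the second factor is non-zero, \cite[Theorem 1.2]{Chen} and Shimura's period relations give the assertion for $\chi'$, exactly as in \cite[\S\,4.2]{Chen}. The representation $\Sym^3\pi$ has a Shalika model. By \cite[Theorem 7.1.2]{GR}, the number
\[
\frac{G(\chi')^2\,L^{(\infty)}(\frac12,\pi,\Sym^3\otimes\chi)}{G(\chi)^2\,L^{(\infty)}(\frac12,\pi,\Sym^3\otimes\chi')}
\]
is therefore ${\rm Aut}(\C)$-equivariant. Gauss sums are multiplicative up to equivariant factors, so the assertion for $\chi$ follows.

\section{Selmer groups of twists}\label{S:Selmer}

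It remains to prove Proposition \ref{P:Selmer}. Controlling Selmer groups by twists of $p$-power order is an idea of Mazur and Rubin \cite{MR2}. Our twists do not change the residual Selmer groups. Instead we make the first obstruction to lifting non-degenerate. That such obstructions are governed by Frobenius elements is familiar from the work of Smith \cite{Smi}.

\subsection{Residual Selmer groups}
Let $\F_L$ be the residue field of $L$, and choose a stable lattice $\mathcal T$ in each $V$. By (\ref{E:local}), $H^1(F_v,\mathcal T(i))$ is free for $v\mid p$, with reduction $H^1(F_v,\bar V(i))$. Let $\bar\cL_v$ be the reduction of $\cL_v(V,i)\cap H^1(F_v,\mathcal T(i))$. It has the same dimension as $\cL_v(V,i)$. Although $i$ runs through $\Z$, there are only finitely many triples $(\bar V(i),u,(\bar\cL_v)_v)$, say $N_0$.

Choose a finite field $k\supset\F_L$ of order $p^f>N_0+1$, with $f\geq3$. Let $\beta$ be a generator of $k^\times$ and $u\in\{1,2\}$. Since $2p^{f-1}+2<p^f-1$, the element $\beta^u$ generates $k$ over $\F_p$ and is not conjugate to $\beta^{-u}$. Choose a large prime $\ell_0\equiv1\pmod{p^f-1}$ modulo which $p$ and all primes below $S_0$ are $(p^f-1)$-th powers. Let $\chi_0$ be a Dirichlet character modulo $\ell_0$ of order $p^f-1$, composed with the norm. Choose $a$ so that $(\zeta-1)^2$ divides a uniformizer of $L$, where $\zeta$ is a primitive $p^a$-th root of unity.

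Put $\Sigma=S_0\cup\{v\mid p\ell_0\infty\}$, and let $G$ be the Galois group of the maximal extension of $F$ unramified outside $\Sigma$. For each of the $N_0$ triples, put $W=\bar V(i)\otimes k(\chi_0^{-u})$ and $W^*=W^\vee(1)$. Their local cohomology vanishes at the finite places of $\Sigma$ not above $p$. Let $\mathfrak X\subset H^1(G,W)$ and $\mathfrak Y\subset H^1(G,W^*)$ be the Selmer groups defined by the $\bar\cL_v\otimes k$ and by their orthogonal complements. The Greenberg--Wiles formula and (\ref{E:balanced}) give
\begin{equation}\label{E:GW}
\dim\mathfrak X-\dim\mathfrak Y=\sum_{v\mid p}\dim\bar\cL_v-\sum_{v\mid\infty}\dim H^0(F_v,W)\leq0 .
\end{equation}

Represent $\mathfrak X$ and $\mathfrak Y$ by $k$-spaces of cocycles. For $x\in\mathfrak X$ and $y\in\mathfrak Y$, the class of $x\cup y$ in $H^2(G,k(1))$ is locally trivial. Since $\Sigma$ generates the class group, it is trivial. Choose cochains $z=z_{x,y}:G\to k(1)$, bilinear in $(x,y)$, with $dz=x\cup y$. If $g\in G$ acts trivially on $\mu_p$ and by a scalar different from $1$ on $W^*$, we define a bilinear form on $\mathfrak X\times\mathfrak Y$ by
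\[
B_g(x,y)=z(g)+\big\langle x(g),\,g(g-1)^{-1}y(g)\big\rangle .
\]
Let $F_1$ be the field generated over $K$ by $\mu_{p^a}$ and the $p^a$-th roots of the $\Sigma$-units of $F$.

\begin{lemma}\label{L:g}
There is $g\in G$, trivial on $F_1$ and acting on each $W$ by a scalar different from $1$, such that for each of the $N_0$ triples the left kernel of $B_g$ is zero.
\end{lemma}
\begin{proof}
Let $g_0$ be an inertia element above $\ell_0$ such that $\beta=\chi_0(g_0)$ generates $k^\times$. After raising it to a power of $p$, we may assume it is trivial on $F_1$. It acts by $\beta^{-u}$ on $W$ and by $\beta^u$ on $W^*$. Let $H$ be the kernel of the action of $G$ on all $W$ and on $\mu_{p^a}$. We look for $g=g_0\gamma$ with $\gamma$ in the commutator subgroup $[H,H]$. Such $\gamma$ are trivial on $F_1$, and all cocycles $x,y$ vanish on them. From $dz=x\cup y$ we obtain
\[
B_{g_0\gamma}=B_{g_0}+z(\gamma),
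\]
and $\gamma\mapsto z(\gamma)$ is a homomorphism from $[H,H]$ to the space of bilinear forms on $\mathfrak X\times\mathfrak Y$. We claim it is surjective.

Since $g_0$ is central in $G/H$ and acts by non-trivial scalars, restriction to $H$ is injective on $\mathfrak X$ and on $\mathfrak Y$. Consider the evaluation map
\[
H\longrightarrow\Hom_k(\mathfrak X,W)\oplus\Hom_k(\mathfrak Y,W^*).
\]
Its image is an $\F_p[G]$-module. By the properties of $\beta$, the algebra $\F_p[g_0]$ acts on the target as $k\times k$. So the image is a direct sum of $k[G]$-submodules of the two summands. By absolute irreducibility, a proper submodule of $\Hom_k(\mathfrak X,W)$ annihilates a non-zero $x$, which contradicts injectivity. The same applies to $\mathfrak Y$. Hence the evaluation map is surjective. If $g_1,g_2\in H$ and $g_1g_2=g_2g_1\gamma$, then
\[
z(\gamma)=\langle x(g_2),y(g_1)\rangle-\langle x(g_1),y(g_2)\rangle .
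\]
Thus all forms of rank one occur, and the claim follows.

Let $\gamma$ vary uniformly in a sufficiently large finite quotient of $[H,H]$. For each triple, $B_{g_0\gamma}$ is uniformly distributed. Counting lines in $\mathfrak X$ and using (\ref{E:GW}), the probability that its left kernel is non-zero is at most
\[
\frac{|k|^{\dim\mathfrak X}-1}{|k|-1}\,|k|^{-\dim\mathfrak Y}<\frac1{|k|-1}<\frac1{N_0}.
\]
So some $\gamma$ works for all triples.
\end{proof}

\subsection{Proof of Proposition \ref{P:Selmer}}
Take a finite quotient of $G$ through which all the cochains above, and the actions on the $W$ and on $F_1$, factor. Let $\q\notin\Sigma$ be a prime of degree one which has $g$ as a Frobenius element in this quotient. These primes have positive density. Since $\q$ splits completely in $F_1$, it splits in $K$, and all $\Sigma$-units are $p^a$-th powers modulo $\q$. By class field theory there is a character $\chi_\q$ of order $p^a$, totally ramified at $\q$, unramified elsewhere, and trivial at all places of $\Sigma$. Then (1) holds.

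Suppose (2) fails for $(V,u)$ and $i$. Let $\cO'$ be the ring of integers of $L(\chi)$, with uniformizer $\varpi'$. Scale a non-zero class so that it is represented by a cocycle $\tilde x$, with values in $\mathcal T(i)\otimes\cO'(\chi^{-u})$, whose class is non-zero modulo $\varpi'$. By the choice of $a$, the ring $A=\cO'/(\zeta-1)\varpi'$ is a $k$-algebra. In $A$ we have $\chi_\q^{-u}=1+(\zeta-1)\lambda$, where $\lambda:G_F\to\F_p$ is a homomorphism which is ramified at $\q$ and zero at $\Sigma$. Regarded as a cochain with values in the untwisted module $W\otimes_kA$, our cocycle satisfies
\[
d\tilde x=-(\zeta-1)\,\lambda\cup\tilde x .
\]
Choose a $k$-linear form $l_0$ on $A/\varpi'$ such that $x=l_0(\tilde x)$ has non-zero class. Choose a $k$-linear form $l_1$ on $A$ with $l_1((\zeta-1)\,\cdot)=l_0$, and put $x'=l_1(\tilde x)$. Then
\[
dx'=-\lambda\cup x ,
\]
and at $v\mid p$ both $x$ and $x'$ are cocycles with classes in $\bar\cL_v\otimes k$.

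Since $g$ acts by non-trivial scalars, $W$ and $W^*$ have no cohomology at $\q$. So $x$ is unramified at $\q$, and its class lies in $\mathfrak X$. Replacing $(x,x')$ by $(x+dw,\,x'+\lambda\cup w)$ for a suitable $w\in W$, we may assume that $x$ is the chosen representative.

For $y\in\mathfrak Y$, the cochain
\[
x'\cup y-\lambda\cup z_{x,y}
\]
is a $2$-cocycle with values in $k(1)$, unramified outside $\Sigma\cup\{\q\}$. At places of $\Sigma$ it equals $x'\cup y$. Its invariant there is zero, by orthogonality above $p$ and by the vanishing of local cohomology elsewhere. By the reciprocity law, its invariant at $\q$ is zero as well.

On the decomposition group at $\q$ we have $y=dw^*$ with $w^*=(g-1)^{-1}y(g)$. Adding $d(x'\cup w^*)$ turns the cocycle into
\[
-\lambda\cup(z_{x,y}+x\cup w^*).
\]
Here $z_{x,y}+x\cup w^*$ is an unramified cocycle with values in the trivial module $k(1)$, and its value at Frobenius is $B_g(x,y)$. As $\lambda$ is ramified at $\q$, local duality forces $B_g(x,y)=0$. This holds for all $y\in\mathfrak Y$ although $x\neq0$, contrary to Lemma \ref{L:g}. The proposition is proved.

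\end{document}
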